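\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\HR}{\mathscr{H}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\HP}{\mathfrak{h}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\LO}{\mathscr{B}}
\newcommand{\Id}{\mathrm{d}}
\newcommand{\el}{\mathrm{el}}
\newcommand{\ph}{\mathrm{ph}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\SP}[2]{\langle #1|#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
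\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Thermal ionization in NRQED]{Thermal ionization in non-relativistic QED\\ at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Combining modular theory with the scattering of high-frequency light, we prove that an atom or molecule which is minimally coupled to black-body radiation has no normal stationary state. We further show that, for every normal initial state, the time-averaged probability of finding all electrons in a bounded region tends to zero. Both results hold for every positive temperature, every non-zero charge, and any number of electrons with Coulomb interactions. No Fermi golden rule condition is imposed. We neglect the Zeeman term and assume that the ultra-violet cut-off function has no zeros. We also assume that the coupling decays at spatial infinity; a logarithmic rate is sufficient.
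\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
This article deals with atoms and molecules exposed to black-body radiation. At zero temperature, a good deal is known about bound states in non-relativistic quantum electrodynamics (QED) without any restriction on the size of the coupling. Ground states exist under a binding condition \cite{GLL}, and states below the ionization threshold are exponentially localized \cite{Gr}. Matte's analysis of the semi-group \cite{Ma} upgrades this to pointwise bounds and, in the scalar case, shows that ground states depend continuously on the model parameters. At positive temperature one expects that no bound state survives, because an electron can gain an unlimited amount of entropy by leaving the nuclei. This phenomenon is called \emph{thermal ionization}.

Its mathematical study was initiated by Fr\"ohlich and Merkli \cite{FM} and continued by Fr\"ohlich, Merkli, and Sigal \cite{FMS}. These authors show that certain idealized atoms have no normal stationary states. The most recent result known to us is due to Hasler and Siebert \cite{HS}. It covers one particle in a smooth, compactly supported potential, linearly coupled to a Bose field, with a spatial cut-off in the coupling. All three articles apply positive commutator methods to the Liouvillian. They require a small coupling constant and rest on Fermi's golden rule. As far as we know, the problem has remained open for the Coulomb potential, with all its infinitely many levels coupled to the field, even at weak coupling. The opposite phenomenon for systems with finitely many levels, return to equilibrium, is treated for weak coupling in \cite{BFS,JP1}.

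We prove thermal ionization non-perturbatively, for $N$ minimally coupled electrons with kinetic and potential energy
\begin{equation*}
\frac12\sum_{j=1}^N\big(-i\nabla_{x_j}-A(x_j)\big)^2+V(x_1,\ldots,x_N).
\end{equation*}
Here $A$ is the quantized vector potential at inverse temperature $\beta\in(0,\infty)$, and $V$ may be the Coulomb potential of any molecule. Let $(\alpha_t)_{t\in\RR}$ be the Heisenberg dynamics. Our main result, Thm.~\ref{thm-main}, says that $\alpha$ has no normal stationary state and that
\begin{equation}\label{intro}
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\varrho\big(\alpha_t(1_{\{|x|\le r\}})\big)\,\Id t=0,
\end{equation}
for every normal state $\varrho$ and every $r>0$. The temperature and the non-zero charge are arbitrary. For hydrogen, \eqref{intro} means that the electron leaves. For $N\ge2$ it means that at least one electron does.

Our model differs from the standard model in three respects. The Zeeman term is absent. The ultra-violet cut-off function must have no zeros, so that Gaussians are admitted and sharp cut-offs are not. Finally, as in \cite{HS}, the coupling contains a spatial cut-off $\kappa$. It may equal $1$ on an arbitrarily large ball and decay as slowly as $(\ln|y|)^{-2}$, but we cannot treat $\kappa=1$; see Rem.~\ref{rem-kappa}.

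Let us describe the proof and the organization of the article. Sect.~\ref{sec-def} introduces the model and quotes the results we use. In Sect.~\ref{sec-apriori} we derive a priori bounds from the KMS condition for the \emph{free} field. They show that the kinetic energy grows at most logarithmically in time, and that a failure of \eqref{intro} produces a normal stationary state.

Given such a state, we show in Sect.~\ref{sec-scatt} that every conserved observable in its support commutes with the scattering operator of every classical light pulse. In Sect.~\ref{sec-cons} we use this to probe the atom. A beam of high frequency acts on the electrons like a scalar potential travelling at the speed of light. Two such potentials, carrying a fine grating and moving in opposite directions, produce a potential which is localized in space \emph{and} time. Hence conserved observables commute with the electron density, and this forces them to be combinations of permutations. In Sect.~\ref{sec-main} we conclude that the stationary state is essentially a Gibbs state, which is impossible since the partition function is infinite. App.~\ref{app} contains an estimate on beams.

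Several of these ideas have precedents. Asymptotic fields go back to H{\o}egh-Krohn \cite{HK}. That stability of a stationary state forces the KMS condition is the theme of \cite{HKT}, and the bounds of Sect.~\ref{sec-apriori} are a form of passivity \cite{PW}. Ergodicity at arbitrary coupling was proved for classical dissipative systems in \cite{JP2}. The potential generated by a beam is the ponderomotive potential known from the Kapitza--Dirac effect \cite{KD}. Creating localized sources by letting waves collide is a technique from inverse problems \cite{KLU}.

\medskip

\emph{General notation.} We write $\dom(\cdot)$ for domains and $\LO(\cdot)$ for the bounded operators on a Hilbert space. We set $\jb{y}:=(1+|y|^2)^{1/2}$ and $\ell(y):=\ln(2+|y|)$. Points of $\RR^3$ are denoted by $y$, and configurations by $x=(x_1,\ldots,x_N)\in\RR^{3N}$. For a function $u$ on $\RR^3$ we put $(\Sigma u)(x):=\sum_ju(x_j)$. A function of $x$ is \emph{symmetric} if it is invariant under permutations of $x_1,\ldots,x_N$. The normalized Haar measure on $SO(3)$ is $\Id R$. Constants $c$ may change from line to line.

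\section{Definitions, assumptions, and earlier results}\label{sec-def}

\subsection{The radiation field at positive temperature}

\noindent
We fix $\beta\in(0,\infty)$ and use the Araki--Woods representation \cite{AW}. Let $\omega(k):=|k|$, let $\Pi(k)$ be the projection onto $k^\perp$, and let
$$
\HP:=\{f\in L^2(\RR^3,\CC^3):\,k\cdot f(k)=0\text{ a.e.}\}.
$$
By $\HP_0$ we denote the continuous elements of $\HP$ with compact support in $\RR^3\setminus\{0\}$. Let $\sF$ be the bosonic Fock space over $\HP\oplus\HP$, with vacuum $\Omega$ and number operator $\cN$. With $n_\beta:=(e^{\beta\omega}-1)^{-1}$ and $f\in\dom(\omega^{-1/2})$ we define
\begin{align*}
f_\beta&:=\big((1+n_\beta)^{1/2}f,\,n_\beta^{1/2}\bar f\big),&\varphi(f)&:=a^\dagger(f_\beta)+a(f_\beta),\qquad W(f):=e^{i\varphi(f)},\\
L&:=\Id\Gamma(\omega\oplus(-\omega)),&\Theta&:=\Id\Gamma\big((1+\omega)\oplus(1+\omega)\big).
\end{align*}
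Then
\begin{equation}\label{ccr}
[\varphi(f),\varphi(g)]=2i\Im\SP fg,\qquad e^{itL}W(f)e^{-itL}=W(e^{it\omega}f).
\end{equation}
Let $\fM_\ph$ be the von Neumann algebra generated by the $W(f)$. The vector $\Omega$ is cyclic and separating for $\fM_\ph$, its modular operator is $e^{-\beta L}$, and $\jb{B}_\beta:=\SP{\Omega}{B\Omega}$ is the black-body state. Since $\ker L=\CC\Omega$, the only elements of $\fM_\ph$ commuting with all $e^{itL}$ are the scalars.

\subsection{The atom and its dynamics}

\noindent
We set
$$
\HR_\el:=L^2(\RR^{3N}),\qquad\HR:=\HR_\el\otimes\sF,\qquad\fM:=\LO(\HR_\el)\otimes\fM_\ph.
$$
The \emph{normal states} on $\fM$ are those given by density matrices on $\HR$. No symmetry is imposed on $\HR_\el$. Our results therefore apply to every symmetry type, and in particular to fermions whose spin is not coupled to the field. The permutation operators on $\HR_\el$ are denoted by $P_\pi$.

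\begin{hyp}\label{hyp}
(a) $\chi:\RR^3\to(0,\infty)$ is continuous and even, and $(1+\omega)^2\chi\in L^2(\RR^3)$.

\noindent(b) $\kappa\in C^2(\RR^3)$ is strictly positive, and $|\partial^\gamma\kappa(y)|\le c\,\ell(y)^{-2}$ for $|\gamma|\le2$.

\noindent(c) $V:\RR^{3N}\to\RR$ is symmetric and infinitesimally bounded with respect to the Laplacian.
\end{hyp}

This hypothesis is in force from now on. The charge is contained in $\chi$.

\begin{ex}
One may take $\chi(k)=q\,e^{-|k|^2/\Lambda^2}$ with arbitrary $q,\Lambda>0$, and
$$
V(x)=-\sum_{j=1}^N\sum_{m=1}^M\frac{Z_m}{|x_j-y_m|}+\sum_{i<j}\frac{\mathfrak{e}^2}{|x_i-x_j|},
$$
with arbitrary $Z_m,\mathfrak{e}\in\RR$ and nuclear positions $y_m\in\RR^3$.
\end{ex}

With the canonical basis $e_1,e_2,e_3$ of $\RR^3$, the components of the vector potential are
$$
A_i(y):=\varphi(G_{i,y}),\qquad G_{i,y}(k):=\kappa(y)\chi(k)\omega(k)^{-1/2}e^{-ik\cdot y}\,\Pi(k)e_i.
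$$
They commute with each other, because $\chi$ is even. The velocity is
$$
v=(v_1,\ldots,v_N),\qquad v_j:=-i\nabla_{x_j}-A(x_j).
$$
Its domain $\dom(v)$ consists of all $\psi\in\HR$ for which $v\psi$, taken in the weak sense, is square-integrable. By the diamagnetic inequality, $V$ is infinitesimally bounded with respect to the form $\|v\psi\|^2$. Let $T$ be the self-adjoint operator associated with the form $\frac12\|v\psi\|^2+\SP\psi{V\psi}$ on $\dom(v)$. In the sense of forms,
\begin{equation}\label{vT}
\|v\psi\|^2\le4\SP\psi{T\psi}+c\|\psi\|^2.
\end{equation}

The operator $T+\Theta$ is a zero temperature Hamiltonian of the type described in \cite[\S2.3]{Ma}, with dispersion relation $1+\omega$. It is self-adjoint and bounded from below on $\sD_0:=\dom(\Delta)\cap\dom(\Theta)$; see \cite{HH,Hi}. Its form domain is
$$
\sV:=\dom(\nabla)\cap\dom(\Theta^{1/2}).
$$
We shall use the following commutator theorem.

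\begin{thm}[\cite{FL,Fr}]\label{thm-comm}
Let $Y\ge1$ be self-adjoint and let $X$ be symmetric on $\dom(Y)$. Assume that $\|X\psi\|\le c\|Y\psi\|$ and $|\SP{X\psi}{Y\psi}-\SP{Y\psi}{X\psi}|\le c\SP\psi{Y\psi}$ on $\dom(Y)$. Then $X$ is essentially self-adjoint on every core of $Y$, and its closure generates a unitary group which restricts to a strongly continuous group on $\dom(Y^{1/2})$.
\end{thm}

We apply it twice. First, let $g\in C^\infty(\RR^{3N},\RR)$ have bounded derivatives of all orders $\ge1$. Taking $Y=1-\Delta+\Theta$, we see that
$$
v_g:=\nabla g\cdot v-\tfrac i2\Delta g
$$
is essentially self-adjoint on $\sD_0$ and on $C_0^\infty\otimes\dom(\Theta)$. Its closure, again denoted $v_g$, is therefore the maximal operator defined in the weak sense. By Trotter's formula the components of $v$ are affiliated with $\fM$, and hence so is $T$.

Second, take $X=T+L$ and $Y=T+\Theta+c$. Their commutator is $[L-\Theta,T]$. This is a sum of products of a component of $v$ and a field operator, so it is form bounded by $Y$. Consequently,
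$$
K:=\overline{(T+L)\!\upharpoonright_{\sD_0}}
$$
is self-adjoint and $e^{-itK}$ is a strongly continuous group on $\sV$. Trotter's formula gives
\begin{equation}\label{cocycle}
e^{-itK}e^{itL}\in\fM,\qquad t\in\RR.
\end{equation}
The dynamics of the system is the automorphism group of $\fM$ defined by
$$
\alpha_t(B):=e^{itK}Be^{-itK}.
$$
A state $\rho$ is \emph{stationary} if $\rho\circ\alpha_t=\rho$ for all $t$. The algebra of conserved observables is $\fM^\alpha:=\{Q\in\fM:\alpha_t(Q)=Q\text{ for all }t\}$.

We abbreviate $\psi_t:=e^{-itK}\psi$. For $\psi\in\sV$, time derivatives of $\psi_t$ are taken in the dual space $\sV^*$. Finally, $\sD\subset\sD_0$ is the dense subspace spanned by the vectors $\phi\otimes W(f)\Omega$ with $\phi\in C_0^\infty(\RR^{3N})$ and $f\in\HP_0$.

\subsection{Two facts from modular theory}

\noindent
Let $F=F^*\in\fM_\ph$. By Araki's perturbation theory, $e^{F-\beta L}$ is the relative modular operator of the vector $\Omega_F:=e^{(F-\beta L)/2}\Omega$ with respect to $\Omega$, and $\|\Omega_F\|^2\le\jb{e^F}_\beta$; see \cite[Thm.~5.1]{DJP}. Thus $\|e^{(F-\beta L)/2}B\Omega\|=\|B^*\Omega_F\|$, which gives the first fact.

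\begin{thm}[\cite{DJP}]\label{thm-araki}
For all $F=F^*\in\fM_\ph$ and $B\in\fM_\ph$,
$$
\|e^{(F-\beta L)/2}B\Omega\|^2\le\|B\|^2\jb{e^F}_\beta.
$$
\end{thm}

The second fact lists properties of Connes' spatial derivative of a state with respect to the vacuum state on the commutant; see also \cite[\S IX.3]{Ta}.

\begin{thm}[\cite{Co}]\label{thm-connes}
Let $\mathscr K$ be a Hilbert space and $\rho$ a faithful normal state on $\LO(\mathscr K)\otimes\fM_\ph$. Then the spatial derivative $D$ of $\rho$ is a positive, injective, self-adjoint operator in $\mathscr K\otimes\sF$ with the following properties:

\noindent{\rm(1)} $D^{it}B'D^{-it}=e^{-i\beta tL}B'e^{i\beta tL}$, for all $B'$ in the commutant $1\otimes\fM_\ph'$.

\noindent{\rm(2)} $\|D^{1/2}(\phi\otimes\Omega)\|^2=\rho(|\phi\rangle\langle\phi|\otimes1)$, for all $\phi\in\mathscr K$.

\noindent{\rm(3)} $D$ commutes with every unitary which normalizes the algebra and preserves both $\rho$ and the vacuum state on the commutant.
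\end{thm}

\section{A priori bounds from the KMS condition}\label{sec-apriori}

\noindent
Since $L$ is unbounded from below, the conservation of $K$ does not control the energy of the electrons. In this section we show that the energy which they can extract from the field is limited by their entropy.

We start with a crude bound. Let $X:=(1+|x|^2+\cN)^{1/2}$ and $X_n:=X(1+X^2/n)^{-1/2}$. Then $X_n$ commutes with $L$ and $V$, and $\|[v,X_n^2]\phi\|\le c\|X_n\phi\|$ uniformly in $n$. Hence $|\frac{\Id}{\Id t}\|X_n\psi_t\|^2|\le c\|v\psi_t\|\|X_n\psi_t\|$. Letting $n\to\infty$ we get
\begin{equation}\label{crude}
\|X\psi_t\|\le\|X\psi\|+c|t|\sup_{|s|\le|t|}\|v\psi_s\|<\infty,\qquad\psi\in\sD.
\end{equation}
For the oscillator $H_\osc:=-\Delta+|x|^2$ on $\HR_\el$ we further have
\begin{equation}\label{osc}
\SP\phi{H_\osc\phi}\le c\|v\phi\|^2+c\|X\phi\|^2.
\end{equation}
Every element of $\sD$ is a multiple of a vector $\sum_l\phi_l\otimes W(f_l)\Omega$ with $\sum_l\|\phi_l\|\le1$. In the proofs of this section we assume that $\psi$ has this form.

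\begin{lem}\label{lem-master}
Let $\psi$ be as above, and let $\theta=1$ or $\theta\in C_0^\infty(\RR^{3N},[0,1])$. Then there exists $c>0$ such that, for all $t\in\RR$, $\delta\in(0,1]$, and $0\le F\in\fM_\ph$, the vector $\eta:=\theta\psi_t$ satisfies
\begin{equation}\label{master}
\SP\eta{F\eta}+\beta\SP\eta{T\eta}\le c+\ln\jb{e^F}_\beta+\delta\SP\eta{H_\osc\eta}+3N\ln(1/\delta).
\end{equation}
\end{lem}

\begin{proof}
Write $\eta=\sum_n\zeta_n\otimes\xi_n$, where $(\zeta_n)$ is an orthonormal eigenbasis of $H_\osc$ with eigenvalues $\varepsilon_n$. Put $p_n:=\|\xi_n\|^2$, so that $\sum_np_n\le1$. We have
$$
\psi_t=e^{-itK}e^{itL}\sum_l\phi_l\otimes W(e^{-it\omega}f_l)\Omega.
$$
By \eqref{cocycle}, $\xi_n=B_n\Omega$ for some $B_n\in\fM_\ph$ with $\|B_n\|\le1$. Thm.~\ref{thm-araki} and Jensen's inequality yield
$$
\SP{\xi_n}{(F-\beta L)\xi_n}\le p_n\ln\big(\jb{e^F}_\beta/p_n\big).
$$
Let $Z:=\sum_ne^{-\delta\varepsilon_n}\le\delta^{-3N}$. We use $p\ln(1/p)\le ap+e^{-a}$ with $a=\delta\varepsilon_n+\ln Z$ and sum over $n$. This gives
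$$
\SP\eta{(F-\beta L)\eta}\le\ln\jb{e^F}_\beta+\delta\SP\eta{H_\osc\eta}+3N\ln(1/\delta)+1.
$$
On the other hand, the IMS formula and $\|K\psi_t\|=\|K\psi\|$ imply
$$
\SP\eta{(T+L)\eta}=\Re\SP{\theta^2\psi_t}{K\psi_t}+\tfrac12\big\||\nabla\theta|\psi_t\big\|^2\le c.
$$
Multiply the last inequality by $\beta$ and add it to the previous one.
\end{proof}

\begin{prop}\label{prop-log}
For every $\psi\in\sD$ there exists $c>0$ such that $\|v\psi_t\|^2\le c\,\ell(t)$, for all $t\in\RR$.
\end{prop}

\begin{proof}
Let $m(\tau):=\sup_{|t|\le\tau}\|v\psi_t\|^2$. We apply \eqref{master} with $\theta=1$, $F=0$, and $1/\delta=2+\SP{\psi_t}{H_\osc\psi_t}$. Together with \eqref{vT}, \eqref{crude}, and \eqref{osc} this gives
$$
m(\tau)\le c\,\ell(\tau)+c\ln(2+m(\tau)).
$$
As $m(\tau)$ is finite, the claim follows.
\end{proof}

\begin{prop}\label{prop-limit}
Assume that there exist $\psi\in\sD$ and $\theta\in C_0^\infty(\RR^{3N},[0,1])$ such that
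$$
\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\|\theta\psi_t\|^2\Id t>0.
$$
Then there exists a normal stationary state.
\end{prop}

\begin{proof}
\emph{Step 1.} We first derive bounds on $\eta=\theta\psi_t$ which are uniform in $t$. Choose $r$ such that $|x_j|<r$ on the support of $\theta$, for all $j$, and put
$$
F_0:=\sum_{|\gamma|\le2}\int_{|y|<r}|\partial^\gamma A(y)|^2\Id y.
$$
In the state $\jb{\cdot}_\beta$, $F_0$ is an integral of squares of jointly Gaussian random variables with finite total variance. Hence $\jb{e^{\varepsilon F_0}}_\beta<\infty$ for some $\varepsilon>0$. Sobolev's inequality gives $|A(y)|^2\le cF_0$ for $|y|<r$, so that
$$
\SP\eta{H_\osc\eta}\le c\big(1+\|v\eta\|^2+\SP\eta{F_0\eta}\big).
$$
We insert $F=\min\{\varepsilon F_0,m\}$ in \eqref{master} and let $m\to\infty$; note that the right hand side of \eqref{master} stays finite. Choosing $\delta$ small and using \eqref{vT}, we obtain
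\begin{equation}\label{unif1}
\sup_t\SP{\theta\psi_t}{H_\osc\theta\psi_t}<\infty.
\end{equation}
Next, we apply \eqref{master} with $\delta=1$ and $F=\mu E$, where $\mu>0$ and $E\in\fM_\ph$ is a projection. We find
\begin{equation}\label{unif2}
\sup_t\SP{\theta\psi_t}{E\theta\psi_t}\le\mu^{-1}\big(c+\ln(1+e^\mu\jb{E}_\beta)\big).
\end{equation}

\emph{Step 2.} Let $\rho\in\fM^*$ be a weak$^*$ cluster point of the functionals $B\mapsto\tau^{-1}\int_0^\tau\SP{\psi_t}{B\psi_t}\Id t$, along a sequence $\tau\to\infty$ which realizes the upper limit. Then $\rho$ is positive and $\alpha$-invariant, and $\rho(\theta^2)>0$.

We claim that $\rho^\theta:=\rho(\theta\,\cdot\,\theta)$ is normal. By \eqref{unif2}, $\rho^\theta(E)\to0$ as $\jb{E}_\beta\to0$, so the restriction of $\rho^\theta$ to $\fM_\ph$ is normal. By the Cauchy--Schwarz inequality, $\rho^\theta(\mathsf P\,\cdot\,\mathsf P)$ is then normal for every finite rank projection $\mathsf P$ on $\HR_\el$. By \eqref{unif1}, $\rho^\theta$ is a norm limit of such functionals. This proves the claim.

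Let $\rho=\rho_{\rm n}+\rho_{\rm s}$ be the decomposition into a normal and a singular part \cite[Thm.~III.2.14]{Ta}. It is unique, so $\rho_{\rm n}$ is $\alpha$-invariant. The functional $\rho_{\rm s}(\theta\,\cdot\,\theta)$ is both singular and normal, and therefore vanishes. Thus $\rho_{\rm n}(\theta^2)>0$, and we may normalize $\rho_{\rm n}$.
\end{proof}

\section{Scattering by external fields}\label{sec-scatt}

\noindent
We now expose the electrons to classical fields. Subsect.~\ref{ssec-ext} relates the resulting scattering operators to conserved observables. Subsect.~\ref{ssec-av} computes their limits for rapidly oscillating fields.

\subsection{Potentials and light pulses}\label{ssec-ext}

\noindent
An \emph{external field} is a family $I=(I_t)_{t\in\RR}$ of operators from $\sV$ to $\HR$ of one of the following two kinds. In both cases $K+I_t$ generates a unitary propagator $U_I(t,s)$ which leaves $\sV$ invariant.

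A \emph{potential} is given by $I_t=\Sigma u(t,\cdot)$, where $u$ is real, and $u$ and $\nabla_yu$ are bounded and continuous. Its propagator is defined by the Dyson series. We also write $u$ in place of $I$.

A \emph{light pulse} is given by a free wave
$$
w(t,y)=\int\hat w(k)e^{i(k\cdot y-|k|t)}\Id k,\qquad\hat w\in\HP_0.
$$
Since $\chi$ has no zeros, $h:=-\frac i2\omega^{1/2}\hat w/\chi$ belongs to $\HP_0$. Set $h_t:=e^{-it\omega}h$ and $b:=\kappa\Re w$. By \eqref{ccr}, $W(h_t)^*A(y)W(h_t)=A(y)+b(t,y)$. Therefore
\begin{equation}\label{pulse}
I_t:=W(h_t)^*TW(h_t)-T=\sum_{j=1}^N\Big(-b(t,x_j)\cdot v_j+\tfrac i2\operatorname{div}b(t,x_j)+\tfrac12|b(t,x_j)|^2\Big),
\end{equation}
where $\operatorname{div}b=\nabla\kappa\cdot\Re w$. Because $W(h_t)=e^{-itL}W(h)e^{itL}$, the propagator is
\begin{equation}\label{pulse2}
U_I(t,s)=W(h_t)^*e^{-i(t-s)K}W(h_s).
\end{equation}

For both kinds of fields we have Duhamel's formula
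\begin{equation}\label{duhamel}
U_I(0,t)\phi(t)-U_I(0,s)\phi(s)=i\int_s^tU_I(0,r)(K+I_r-i\partial_r)\phi(r)\,\Id r.
\end{equation}
It holds whenever $\phi\in C(\RR,\sV)\cap C^1(\RR,\sV^*)$ and $(K+I_r-i\partial_r)\phi(r)$ is locally integrable in $\HR$. We call $I$ \emph{short range} if $\int_\RR\|I_t\psi_t\|\Id t<\infty$, for all $\psi$ in some subset of $\sD$ which is dense in $\HR$. In that case \eqref{duhamel} shows that the following strong limits exist, and we define the scattering operator $S(I)$:
$$
M_\pm(I):=\lim_{t\to\pm\infty}U_I(0,t)e^{-itK},\qquad S(I):=M_+(I)^*M_-(I).
$$

\begin{lem}\label{lem-commute}
Let $\rho$ be a normal stationary state with support projection $e\in\fM^\alpha$, and let $Q\in e\fM^\alpha e$. If the light pulses given by $w$ and $-w$ are short range, then $Q$ commutes with their scattering operators.
\end{lem}

\begin{proof}
\emph{Step 1.} We show that $[B,W(h_t)]\to0$ strongly as $|t|\to\infty$, for every $B\in\fM$. Let $\fM_0$ be the linear span of the operators $B_\el\otimes W(f)$. For $B_0\in\fM_0$ the commutator tends to zero in norm, by the Riemann--Lebesgue lemma. Since $\Omega$ is cyclic for $\fM_\ph'$, it suffices to test general $B$ on the vectors $\xi=\phi\otimes\Omega$, $\|\phi\|=1$.

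Given $\varepsilon>0$, pick $B'\in\fM_\ph'$ with $\|W(h)\Omega-B'\Omega\|<\varepsilon$. Then $W(h_t)\xi$ is $\varepsilon$-close to $e^{-itL}B'e^{itL}\xi$, for all $t$, and $e^{-itL}B'e^{itL}\in\fM'$. For $B_0\in\fM_0$ with $\|B_0\|\le\|B\|$ it follows that
$$
\limsup_{|t|\to\infty}\|[B,W(h_t)]\xi\|\le(1+\|B'\|)\|(B-B_0)\xi\|+2\varepsilon\|B\|.
$$
By Kaplansky's density theorem the first term can be made arbitrarily small.

\emph{Step 2.} By \eqref{pulse2}, the strong limits
$$
W_\pm(h):=\lim_{t\to\pm\infty}\alpha_t(W(h_t))=W(h)M_\pm(I)
$$
exist, and likewise for $-h$. Moreover, $W_\pm(h)^*=W_\pm(-h)$ and $S(I)=W_+(h)^*W_-(h)$. For every $B\in\fM^\alpha$, stationarity and Step~1 give
$$
\rho\big(|[B,W_\pm(h)]|^2\big)=\lim_{t\to\pm\infty}\rho\big(|[B,W(h_t)]|^2\big)=0.
$$
This means that $[B,W_\pm(h)]e=0$. Taking $B=e$, for both $h$ and $-h$, we see that $e$ commutes with $W_\pm(h)$. Taking $B=Q$, we then get $[Q,W_\pm(h)]=[Q,W_\pm(h)]e=0$.
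\end{proof}

\subsection{Rapidly oscillating fields}\label{ssec-av}

\noindent
A narrow beam keeps its amplitude for a long time. To obtain short range estimates which are uniform in the frequency, we average over its orientation. A family $(I^R)_{R\in SO(3)}$ of time-dependent operators from $\sV$ to $\HR$ is called \emph{dispersive} if
\begin{equation}\label{disp}
\int\|I_t^R\phi\|\,\Id R\le\frac{c}{\jb t\,\ell(t)^2}\big(\|\phi\|+\|v\phi\|\big),\qquad\phi\in\sV,\ t\in\RR.
\end{equation}
By Prop.~\ref{prop-log}, this implies
\begin{equation}\label{tail}
\int_{|t|>\tau}\int\|I_t^R\psi_t\|\,\Id R\,\Id t\le c_\psi\,\ell(\tau)^{-1/2},\qquad\psi\in\sD,\ \tau\ge0,
\end{equation}
where $c_\psi$ depends only on $\psi$ and on the constant in \eqref{disp}. In particular, a dispersive family of external fields is short range for a.e.\ $R$.

\begin{lem}\label{lem-av}
Let $(u^R)_R$ be a dispersive family of potentials. For all large $\lambda\in\NN$, let $(I^{\lambda,R})_R$ be a dispersive family of external fields, and assume that
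$$
\|I_t^{\lambda,R}\phi\|\le c(\lambda\|\phi\|+\|v\phi\|).
$$
Let $C_t=C^{\lambda,R}(t,x)$ be $C^2$-functions with bounded derivatives and $|C_t-1|\le c/\lambda$. Put
$$
J_t^{\lambda,R}:=[T,C_t]+I_t^{\lambda,R}C_t-i\partial_tC_t,
$$
and assume the following:
\begin{enumerate}
\item[(a)] $(J^{\lambda,R})_R$ satisfies \eqref{disp} with a $\lambda$-independent constant.
\item[(b)] For every $R$ we have, in the norm of operators from $\sV$ to $\HR$ and locally uniformly in $t$,
$$
J_t^{\lambda,R}=\Sigma u^R(t,\cdot)+\sum_le^{i\lambda(k_l\cdot x-\varpi_lt)}J_{l,t}+O(1/\lambda).
$$
Here the sum is finite, $k_l\in\RR^{3N}\setminus\{0\}$, $\varpi_l\in\RR$, and $J_{l,t}:\sV\to\HR$ is strongly continuous in $t$. None of these depends on $\lambda$.
\end{enumerate}
If a bounded operator commutes with $S(I^{\lambda,R})$, for all large $\lambda$ and a.e.\ $R$, then it commutes with $S(u^R)$, for a.e.\ $R$.
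\end{lem}

\begin{proof}
We write $U^\lambda$ and $U$ for the propagators of $I^{\lambda,R}$ and $u^R$, and often drop the superscripts on $I$, $J$, and $u$.

\emph{Step 1.} Fix $R$ and $t$. For $k\ne0$, $\varpi\in\RR$, and $g\in L^1([0,t],\HR)$ we claim that
\begin{equation}\label{RL}
\int_0^tU^\lambda(0,r)e^{i\lambda(k\cdot x-\varpi r)}g(r)\,\Id r\longrightarrow0,\qquad\lambda\to\infty.
\end{equation}
By density we may assume that $g(r)=\gamma(r)\xi$, where $\xi\in\sD_0$ and $\gamma$ is smooth with compact support in the interior of the interval. Then $\phi(r):=e^{i\lambda(k\cdot x-\varpi r)}g(r)$ satisfies
$$
(K+I_r-i\partial_r)\phi(r)=\tfrac12\lambda^2|k|^2\phi(r)+O(\lambda).
$$
Inserting this in \eqref{duhamel}, whose left hand side vanishes, we see that the integral in \eqref{RL} is $O(1/\lambda)$.

\emph{Step 2.} Let $\xi\in\sV$ and $\phi(r):=U(r,t)\xi$. Then
$$
(K+I_r-i\partial_r)C_r\phi(r)=\big(J_r-C_r\Sigma u(r,\cdot)\big)\phi(r).
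$$
By \eqref{duhamel}, (b), and \eqref{RL}, we get $U^\lambda(0,t)C_t\xi-C_0U(0,t)\xi\to0$. Hence $U^\lambda(0,t)\to U(0,t)$ strongly, for all $R$ and $t$.

\emph{Step 3.} Let $\psi\in\sD$. We have $(K+I_r-i\partial_r)C_r\psi_r=J_r\psi_r$. By \eqref{duhamel}, (a), and \eqref{tail},
$$
\int\big\|M_\pm(I^{\lambda,R})\psi-U^\lambda(0,\pm\tau)\psi_{\pm\tau}\big\|\,\Id R\le c_\psi\big(\ell(\tau)^{-1/2}+1/\lambda\big).
$$
The same bound without the term $1/\lambda$ holds for $u^R$. Together with Step~2 and dominated convergence this shows that
$$
\int\|M_\pm(I^{\lambda,R})\psi-M_\pm(u^R)\psi\|\,\Id R\longrightarrow0.
$$
By density this extends to all $\psi\in\HR$. Therefore every matrix element of $S(I^{\lambda,R})$ converges in $L^1(\Id R)$ to the corresponding one of $S(u^R)$. Since $\HR$ is separable, the assertion follows.
\end{proof}

\section{Conserved observables}\label{sec-cons}

\noindent
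In this section we determine the conserved observables in the support of a normal stationary state. The main step is the following proposition.

\begin{prop}\label{prop-density}
Let $\rho$ be a normal stationary state with support projection $e$, and let $Q\in e\fM^\alpha e$. Then $Q$ commutes with all bounded symmetric functions of $x$.
\end{prop}

\begin{proof}
We call $a(y)=\int\hat a(q)e^{iq\cdot y}\Id q$ an \emph{envelope} if $\hat a\in C_0^\infty(\RR^3)$. Let $\sP$ be the real linear span of the functions $|a|^2$, where $a$ is an envelope. By polarization, $\sP$ contains $\Re(a\bar a')$ for any two envelopes $a$ and $a'$. Hence $\sP$ is invariant under multiplication by $\cos(\lambda y_2)$, and it is dense in the space of real Schwartz functions. For $f=(f_+,f_-)\in\sP^2$ we consider the potentials
$$
u_f^R(t,y):=\kappa(y)^2\big(f_+(Ry-te_1)+f_-(Ry+te_1)\big).
$$
All families of operators used below are dispersive. This follows from Lem.~\ref{lem-beam}(2), Hyp.~\ref{hyp}(b), and the Cauchy--Schwarz inequality for $\Id R$.

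\emph{Step 1.} Let $a_1,\ldots,a_m$ be envelopes and $n_1,\ldots,n_m\in\{e_1,-e_1\}$. We show that, for a.e.\ $R$, $Q$ commutes with the scattering operator of
\begin{equation}\label{pond}
u^R(t,y):=\frac{\kappa(y)^2}4\sum_{l=1}^m|a_l(Ry-tn_l)|^2.
\end{equation}
Let $w^\lambda_{a,n}$ be the beam defined in \eqref{beam}, and let $I^{\lambda,R}$ be the light pulse given by
$$
w(t,y):=\sum_{l=1}^mR^{-1}w^{l\lambda}_{a_l,n_l}(t,Ry).
$$
By Lem.~\ref{lem-commute}, $Q$ commutes with $S(I^{\lambda,R})$ for a.e.\ $R$.

We apply Lem.~\ref{lem-av} with $C_t=1$. Its assumption (a) holds because the bounds in Lem.~\ref{lem-beam} are uniform in $\lambda$. By Lem.~\ref{lem-beam}(1), locally uniformly in $t$,
$$
b(t,y)=\kappa(y)R^{-1}e_2\sum_{l=1}^m\Re\big(e^{il\lambda(n_l\cdot Ry-t)}a_l(Ry-tn_l)\big)+O(1/\lambda).
$$
Thus the first two terms in \eqref{pulse} oscillate in $x$. The function $|b|^2/2$ equals $u^R$, up to $O(1/\lambda)$ and terms with wave vectors $\pm2\lambda lR^{-1}n_l$ or $\pm\lambda R^{-1}(ln_l\pm l'n_{l'})$, $l\ne l'$. These wave vectors are non-zero. This verifies (b).

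\emph{Step 2.} We show that, for every $f\in\sP^2$, $Q$ commutes with $S(u_f^R)$ for a.e.\ $R$. By Step~1 this is true if $f_+$ and $f_-$ are combinations of functions $|a_l|^2$ with positive coefficients. We remove the sign condition from one coefficient at a time.

So consider $u_z=u'+zu''$, where $u'$ is real and $u''\ge0$. Assume that $u'$ and $u''$ are short range on a common dense subset of $\sD$, and that $Q$ commutes with $S(u_z)$ for all rational $z>0$. In each step of the induction this is the case for a.e.\ $R$. For $\Im z\le0$ and $t\ge s$, the propagator $U_{u_z}(t,s)$ is a contraction, and it is an entire function of $z$. By Duhamel's formula,
$$
U_{u_z}(0,-\tau)e^{i\tau K}\qquad\text{and}\qquad U_{u_z}(\tau,0)^*e^{-i\tau K}
$$
converge strongly as $\tau\to\infty$, locally uniformly in $\{\Im z\le0\}$. Hence $S(u_z)$, $z\in\RR$, extends to a function which is weakly continuous on this closed half-plane and analytic in its interior. Its commutator with $Q$ vanishes on $(0,\infty)$. By the reflection principle it vanishes identically.

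\emph{Step 3.} We show that, for every $f\in\sP^2$, $Q$ commutes with $S(-(u_f^R)^2)$ for a.e.\ $R$. Abbreviate $u:=u_f^R$ and $\sigma(y):=\lambda(Ry)_2$, and set
$$
I_t^{\lambda,R}:=\lambda\,\Sigma(u\cos\sigma),\qquad C_t:=1-\frac2\lambda\,\Sigma(u\cos\sigma).
$$
The potential $I^{\lambda,R}$ is of the form treated in Step~2, with profiles $\lambda f_\pm\cos(\lambda y_2)\in\sP$. Hence $Q$ commutes with $S(I^{\lambda,R})$ for a.e.\ $R$.

We have $[T,C_t]=-i\nabla C_t\cdot v-\frac12\Delta C_t$. The term of order $\lambda$ in $-\frac12\Delta C_t$ equals $-I^{\lambda,R}_t$. With $\nu:=R^{-1}e_2$ we thus obtain
$$
J_t^{\lambda,R}=-2\sum_{j=1}^N\sin\sigma(x_j)\,\big(iu(t,x_j)\,\nu\cdot v_j+\nu\cdot\nabla u(t,x_j)\big)-2\big(\Sigma(u\cos\sigma)\big)^2+O(1/\lambda).
$$
Every term, including the remainder, has bounded coefficients and contains $u$ or one of its derivatives of order $\le2$ as a factor. Therefore assumption (a) of Lem.~\ref{lem-av} is satisfied. The only part which does not oscillate in $x$ is $-\Sigma(u^2)$. So (b) holds as well, and Lem.~\ref{lem-av} proves the claim.

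\emph{Step 4.} Replacing $f$ by $z^{1/2}f$, we see that, for a.e.\ $R$, $Q$ commutes with $S_z:=S(-zu^2)$ for all rational $z>0$. Fix $\phi,\psi\in\sD$. By \eqref{duhamel},
$$
(S_z-1)\psi=iz\,M_+(-zu^2)^*\int_\RR U_{-zu^2}(0,t)\,\Sigma(u^2)\,\psi_t\,\Id t,
$$
and an analogous formula holds for $(S_z^*-1)\phi$. As $z\downarrow0$, we have $M_\pm(-zu^2)\to1$ and $U_{-zu^2}(0,t)\to e^{itK}$ strongly. Dividing the identity $\SP\phi{[Q,S_z]\psi}=0$ by $z$, we obtain
$$
\int_\RR\SP\phi{[Q,\alpha_t(\Sigma(u_f^R)^2)]\psi}\,\Id t=0,\qquad\text{for a.e. }R.
$$
We subtract the same identity with $-f_-$ in place of $f_-$. Only the mixed term remains. It decays rapidly in $t$ and depends continuously on $R$ and, in the Schwartz topology, on $f_\pm$. Consequently,
\begin{equation}\label{local}
\Big[Q,\int_\RR\alpha_t\big(\Sigma g(t,\cdot)\big)\,\Id t\Big]=0
\end{equation}
holds for $g(t,y)=\kappa(y)^4f_+(y-te_1)f_-(y+te_1)$ and all $f_\pm\in C_0^\infty(\RR^3)$.

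The functions $y_1-t$, $y_1+t$, $y_2$, $y_3$ are coordinates on $\RR^4$, and $\kappa>0$. Hence every compactly supported continuous function on $\RR^4$ is a uniform limit of linear combinations of such $g$, with supports in a fixed compact set. So \eqref{local} holds for all of them. Letting $g$ concentrate at $t=0$, we see that $Q$ commutes with $\Sigma g$, for every compactly supported continuous function $g$ on $\RR^3$. These functions separate the orbits of the permutation group, and so they generate all bounded symmetric functions.
\end{proof}

\begin{prop}\label{prop-perm}
If $Q\in\fM^\alpha$ commutes with all bounded symmetric functions of $x$, then $Q$ is a linear combination of the operators $P_\pi\otimes1$.
\end{prop}

\begin{proof}
The operators with these properties form a von Neumann algebra, so we may assume that $Q$ is unitary.

\emph{Step 1.} Let $g\in C_0^\infty(\RR^{3N},\RR)$ be symmetric. The self-adjoint operator
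$$
\lambda^{-1}\big(e^{-i\lambda g}Ke^{i\lambda g}-\tfrac12\lambda^2|\nabla g|^2\big)
$$
commutes with $Q$ and equals $\lambda^{-1}K+v_g$ on its core $\sD_0$. As $\lambda\to\infty$, it converges to $v_g$ in the strong resolvent sense. Hence $Q$ commutes with $v_g$.

\emph{Step 2.} Let $\cO:=\{x:x_i\ne x_j\text{ for }i\ne j\}$. Near any point of $\cO$, each of the $3N$ coordinate functions agrees with a symmetric function in $C_0^\infty(\cO)$. Using a symmetric partition of unity, we find real symmetric functions $\theta_l,g_l\in C_0^\infty(\cO)$ with the following properties. The family $(\theta_l)$ is locally finite, $\Delta g_l=0$ on the support of $\theta_l$, and
$$
\sum_l\theta_l^2\,\nabla g_l\otimes\nabla g_l=1\quad\text{on }\cO.
$$
Let $\psi\in\dom(v)$. By Step~1, $Q\psi$ belongs to every $\dom(v_{g_l})$. Therefore $vQ\psi$ exists weakly on $\cO$, and
$$
\int_\cO\|vQ\psi\|_\sF^2\,\Id x=\sum_l\|\theta_lv_{g_l}Q\psi\|^2=\sum_l\|\theta_lv_{g_l}\psi\|^2=\|v\psi\|^2.
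$$
The complement of $\cO$ has codimension three. It can thus be removed from test functions by cut-off functions whose gradients tend to zero in $L^2_{\rm loc}$. It follows that $Q\psi\in\dom(v)$ and $\|vQ\psi\|=\|v\psi\|$. The same is true for $Q^*$. As $V$ is symmetric, we conclude that $Q$ commutes with $T$.

\emph{Step 3.} We have $K-T=L$ on $\sD_0$, which is a core for $L$. By Trotter's formula, $Q$ commutes with $e^{itL}$. Its matrix elements with respect to $\HR_\el$ are therefore scalars, that is, $Q\in\LO(\HR_\el)$.

An operator on $\HR_\el$ which commutes with the symmetric functions has the form $Q=\sum_\pi q_\pi(x)P_\pi$ with $q_\pi\in L^\infty$. Compressing Step~1 to $\HR_\el\otimes\Omega$ shows that $Q$ commutes with $-i\nabla g\cdot\nabla-\frac i2\Delta g$, for all $g$ as above. So does every $P_\pi$. Hence $\sum_\pi(\nabla g\cdot\nabla q_\pi)P_\pi=0$ in the sense of distributions. Testing with functions supported in small balls in $\cO$, we find $\nabla q_\pi=0$ on $\cO$. Since $\cO$ is connected, all $q_\pi$ are constant.
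\end{proof}

\section{Thermal ionization}\label{sec-main}

\noindent
We can now prove our main result.

\begin{thm}\label{thm-main}
Assume Hyp.~\ref{hyp}, and let $N\in\NN$ and $\beta\in(0,\infty)$ be arbitrary. Then the following holds:

\smallskip
\noindent{\rm(1)} The dynamics $(\alpha_t)_{t\in\RR}$ has no normal stationary state.

\smallskip
\noindent{\rm(2)} For every normal state $\varrho$ on $\fM$ and every $r>0$,
$$
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\varrho\big(\alpha_t(1_{\{|x|\le r\}})\big)\,\Id t=0.
$$
\end{thm}

\begin{proof}
(1): Suppose that $\rho$ is a normal stationary state, with support projection $e$. By Props.~\ref{prop-density} and~\ref{prop-perm}, the algebra $e\fM^\alpha e$ is contained in the span of the operators $P_\pi\otimes1$. In particular it is finite-dimensional, and $e=e_\el\otimes1$. The state $\rho$ is faithful on $e\fM e=\LO(e_\el\HR_\el)\otimes\fM_\ph$. We restrict all operators to $e\HR$, which reduces $K$, and let $D$ be the spatial derivative of Thm.~\ref{thm-connes}.

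By \eqref{cocycle}, $e^{isK}$ and $e^{isL}$ induce the same automorphism of the commutant, and this automorphism preserves the vacuum state. Thm.~\ref{thm-connes}(3) thus shows that $D$ commutes with $e^{isK}$. Hence $t\mapsto D^{it}e^{i\beta tK}$ is a unitary group which commutes with $e^{isK}$. By Thm.~\ref{thm-connes}(1) it also commutes with the commutant of $e\fM e$. So it lies in the finite-dimensional algebra $e\fM^\alpha e$. Consequently, $D=Be^{-\beta K}$, for some bounded operator $B\ge c_0>0$ commuting with $K$.

For normalized $\phi\in e_\el\HR_\el\cap C_0^\infty(\RR^{3N})$, Thm.~\ref{thm-connes}(2) and Jensen's inequality now give
\begin{equation}\label{gibbs}
\rho(|\phi\rangle\langle\phi|\otimes1)\ge c_0\exp\big(-\beta\SP{\phi\otimes\Omega}{K(\phi\otimes\Omega)}\big)\ge c_0\exp\big(-c\|\phi\|_{H^1}^2\big).
\end{equation}
Such a $\phi$ exists. Indeed, $e_\el$ is a non-zero combination of permutations, so it does not annihilate a non-zero test function supported in a sufficiently small ball in $\cO$. Moreover, $e_\el$ commutes with simultaneous translations of all electrons. Translating $\phi$, we obtain an infinite orthonormal sequence in $e_\el\HR_\el$ with constant $H^1$-norm. Summing \eqref{gibbs} over this sequence yields $\rho(1)=\infty$, a contradiction.

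(2): By (1) and Prop.~\ref{prop-limit}, $\tau^{-1}\int_0^\tau\|\theta\psi_t\|^2\Id t\to0$, for all $\psi\in\sD$ and $\theta\in C_0^\infty(\RR^{3N},[0,1])$. We choose $\theta=1$ on $\{|x|\le r\}$. Since $\sD$ is dense, the assertion follows for all vector states, and then for all density matrices.
\end{proof}

\begin{rem}\label{rem-kappa}
The decay of $\kappa$ is used only to obtain \eqref{tail}. For $\kappa=1$ the time integral there misses convergence by a power of a logarithm. The reason is that our estimates do not exclude an ionized electron which travels along with the outgoing pulse. Removing $\kappa$ by our method would require a propagation estimate on the light cone, which we have not proved.
\end{rem}

\appendix

\section{Dispersion of high-frequency beams}\label{app}

\noindent
Let $n\in\{e_1,-e_1\}$, $\hat a\in C_0^\infty(\RR^3)$, and $a(y):=\int\hat a(q)e^{iq\cdot y}\Id q$. For large $\lambda$ we define the free wave
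\begin{equation}\label{beam}
w^\lambda_{a,n}(t,y):=\int\hat a(q)\,\Pi(\lambda n+q)e_2\,e^{i(\lambda n+q)\cdot y-i|\lambda n+q|t}\,\Id q.
\end{equation}

\begin{lem}\label{lem-beam}
{\rm(1)} The waves $w^\lambda_{a,n}$ are uniformly bounded and, uniformly in $y$,
$$
w^\lambda_{a,n}(t,y)=e^{i\lambda(n\cdot y-t)}a(y-tn)\,e_2+O(\jb t/\lambda).
$$
{\rm(2)} Let $m=w^\lambda_{a,n}$, or let $m(t,y)=f(y-tn)$ with a Schwartz function $f$. Then there exists $c>0$, independent of $\lambda$, such that
$$
\sup_{y\in\RR^3}\ell(y)^{-4}\int|m(t,Ry)|^2\,\Id R\le c\jb t^{-2}\ell(t)^{-4},\qquad t\in\RR.
$$
\end{lem}

\begin{proof}
We write $q_\perp$ and $y_\perp$ for the components orthogonal to $n$. On the support of $\hat a$,
$$
|\lambda n+q|=\lambda+n\cdot q+\lambda^{-1}\Phi_\lambda(q),
$$
where $\Phi_\lambda\to|q_\perp|^2/2$ together with all derivatives. Furthermore, $\Pi(\lambda n+q)e_2=e_2+O(1/\lambda)$, again with all derivatives. This proves (1).

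Up to a factor of modulus one, the phase factor in \eqref{beam} is
$$
\exp\big(iq\cdot(y-tn)-i(t/\lambda)\Phi_\lambda(q)\big).
$$
For $|y|\le|t|/2$ and large $\lambda$, the derivative of this phase in the direction $n$ has modulus at least $|t|/4$. Two integrations by parts give
\begin{equation}\label{A1}
|m(t,y)|\le c\jb t^{-2},\qquad|y|\le|t|/2.
\end{equation}
Next, let $s:=1+|t|/\lambda$. Stationary phase in the two variables $q_\perp$, with parameter $t/\lambda$, gives $|m|\le c/s$, uniformly in $y$. If $|y_\perp|$ exceeds a sufficiently large multiple of $s$, then the $q_\perp$-gradient of the phase has modulus at least $|y_\perp|/2$, and integration by parts gives $|m|\le c|y_\perp|^{-3}$. Altogether,
\begin{equation}\label{A2}
|m(t,y)|\le cs^{-1}\jb{y_\perp/s}^{-2},\qquad y\in\RR^3.
\end{equation}
For $m(t,y)=f(y-tn)$, the bounds \eqref{A1} and \eqref{A2} are obvious, with $s=1$.

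For $|y|\le|t|/2$, the estimate in (2) follows from \eqref{A1}. For $r:=|y|>|t|/2$ we integrate the square of \eqref{A2} over the sphere of radius $r$. The two caps $\{|y_\perp|\le r/2\}$ contribute at most $c\int_{\RR^2}s^{-2}\jb{y_\perp/s}^{-4}\Id y_\perp=c'$. The remaining belt contributes at most $c(r/s)^2\jb{r/s}^{-4}\le c$. Since $m$ is bounded, it follows that $\int|m(t,Ry)|^2\Id R\le c\jb r^{-2}$. This proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} H.~Araki and E.J.~Woods, Representations of the canonical commutation relations describing a nonrelativistic infinite free Bose gas. \emph{J. Math. Phys.} \textbf{4} (1963), 637--662.

\bibitem{BFS} V.~Bach, J.~Fr\"ohlich, and I.M.~Sigal, Return to equilibrium. \emph{J. Math. Phys.} \textbf{41} (2000), 3985--4060.

\bibitem{Co} A.~Connes, On the spatial theory of von Neumann algebras. \emph{J. Funct. Anal.} \textbf{35} (1980), 153--164.

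\bibitem{DJP} J.~Derezi\'nski, V.~Jak\v{s}i\'c, and C.-A.~Pillet, Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states. \emph{Rev. Math. Phys.} \textbf{15} (2003), 447--489.

\bibitem{FL} W.G.~Faris and R.B.~Lavine, Commutators and self-adjointness of Hamiltonian operators. \emph{Commun. Math. Phys.} \textbf{35} (1974), 39--48.

\bibitem{Fr} J.~Fr\"ohlich, Application of commutator theorems to the integration of representations of Lie algebras and commutation relations. \emph{Commun. Math. Phys.} \textbf{54} (1977), 135--150.

\bibitem{FM} J.~Fr\"ohlich and M.~Merkli, Thermal ionization. \emph{Math. Phys. Anal. Geom.} \textbf{7} (2004), 239--287.

\bibitem{FMS} J.~Fr\"ohlich, M.~Merkli, and I.M.~Sigal, Ionization of atoms in a thermal field. \emph{J. Stat. Phys.} \textbf{116} (2004), 311--359.

\bibitem{Gr} M.~Griesemer, Exponential decay and ionization thresholds in non-relativistic quantum electrodynamics. \emph{J. Funct. Anal.} \textbf{210} (2004), 321--340.

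\bibitem{GLL} M.~Griesemer, E.H.~Lieb, and M.~Loss, Ground states in non-relativistic quantum electrodynamics. \emph{Invent. Math.} \textbf{145} (2001), 557--595.

\bibitem{HKT} R.~Haag, D.~Kastler, and E.B.~Trych-Pohlmeyer, Stability and equilibrium states. \emph{Commun. Math. Phys.} \textbf{38} (1974), 173--193.

\bibitem{HH} D.~Hasler and I.~Herbst, On the self-adjointness and domain of Pauli--Fierz type Hamiltonians. \emph{Rev. Math. Phys.} \textbf{20} (2008), 787--800.

\bibitem{HS} D.~Hasler and O.~Siebert, Thermal ionization for short-range potentials. \emph{J. Stat. Phys.} \textbf{182} (2021), article 17.

\bibitem{Hi} F.~Hiroshima, Self-adjointness of the Pauli--Fierz Hamiltonian for arbitrary values of coupling constants. \emph{Ann. Henri Poincar\'e} \textbf{3} (2002), 171--201.

\bibitem{HK} R.~H{\o}egh-Krohn, Asymptotic fields in some models of quantum field theory.~I. \emph{J. Math. Phys.} \textbf{9} (1968), 2075--2080.

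\bibitem{JP1} V.~Jak\v{s}i\'c and C.-A.~Pillet, On a model for quantum friction III. Ergodic properties of the spin-boson system. \emph{Commun. Math. Phys.} \textbf{178} (1996), 627--651.

\bibitem{JP2} V.~Jak\v{s}i\'c and C.-A.~Pillet, Ergodic properties of classical dissipative systems~I. \emph{Acta Math.} \textbf{181} (1998), 245--282.

\bibitem{KD} P.L.~Kapitza and P.A.M.~Dirac, The reflection of electrons from standing light waves. \emph{Proc. Cambridge Philos. Soc.} \textbf{29} (1933), 297--300.

\bibitem{KLU} Y.~Kurylev, M.~Lassas, and G.~Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations. \emph{Invent. Math.} \textbf{212} (2018), 781--857.

\bibitem{Ma} O.~Matte, Continuity properties of the semi-group and its integral kernel in non-relativistic QED. \emph{Rev. Math. Phys.} \textbf{28} (2016), 1650011.

\bibitem{PW} W.~Pusz and S.L.~Woronowicz, Passive states and KMS states for general quantum systems. \emph{Commun. Math. Phys.} \textbf{58} (1978), 273--290.

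\bibitem{Ta} M.~Takesaki, \emph{Theory of operator algebras I, II}. Springer, Berlin, 2002, 2003.

\end{thebibliography}

\end{document}
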